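\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{cora}{Corollary A}
\newtheorem*{corb}{Corollary B}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sm}{\smallsetminus}

\begin{document}

\title[Small representations come from homology]{Small representations of the twist subgroup come from homology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{57K20, 20F65, 20C99}
\keywords{Mapping class groups, nonorientable surfaces, twist subgroup, Torelli group, linear representations, finite quotients}

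\begin{abstract}
We prove that, over any field, an irreducible representation of the twist subgroup $\T_g$ of dimension less than $2^{g/10-2}$ factors through the action on the first homology of the nonorientable surface of genus $g$. For the mapping class group of the orientable surface of genus $g$ the same holds in dimension less than $2^{g/2-2}$, and there an exponential bound is the best one can have. We deduce that the Torelli group has nilpotent image in every finite quotient whose order is below a doubly exponential bound, and we list the finite simple quotients in this range.
\end{abstract}

\maketitle

\section{Introduction}

Let $N_g$ and $\Sigma_g$ be the closed connected nonorientable and orientable surfaces of genus $g$. The Dehn twists about two-sided curves generate the twist subgroup $\T_g$, of index two in the mapping class group $\Mod(N_g)$. Both $\T_g$ and $\Mod(\Sigma_g)$ act on the first integral homology of the surface, and the kernel of this action is the Torelli group.

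Altun\"oz, Pamuk and Y{\i}ld{\i}z \cite{apy} proved that $\T_g$ is generated by two elements when $g$ is large, and they carried their generators over to the finite quotients defined by homology modulo $2$. We ask which other linear or finite groups are quotients of $\T_g$ and of $\Mod(\Sigma_g)$, and how large such a quotient has to be before it sees more than homology.

The known answers concern small dimensions. The complex representations of $\Mod(\Sigma_g)$ were determined in dimension less than $2g$ by Franks and Handel \cite{fh} and Korkmaz \cite{ko}, in dimension $2g$ by Korkmaz, in dimension $2g+1$ by Kasahara \cite{ka}, and in dimension at most $4g-4$ by Kaufmann, Salter, Zhang and Zhong \cite{kszz}. Brevidelli \cite{br} has recently studied the kernels of representations of dimension at most $g(g-1)$. For nonorientable surfaces, Szepietowski \cite{sz1} treated dimension at most $g-1$. We reach exponential dimension, in every characteristic (see Theorem~\ref{tdeg} and the end of Section~\ref{S3}).

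\begin{thma}
Let $V$ be a representation, over any field, of one of the following groups:
\begin{enumerate}
\item $\T_g$, where $g\geq 25$ and $\dim V<2^{g/10-2}$;
\item $\Mod(\Sigma_g)$, where $g\geq 5$ and $\dim V<2^{g/2-2}$.
\end{enumerate}
Then the Torelli group acts unipotently on $V$. In particular, if $V$ is irreducible, then it factors through the action on the first integral homology.
\end{thma}

The proof also covers surfaces with one boundary component. Over $\C$ the theorem leads to a classification.

\begin{cora}
An irreducible complex representation as in Theorem~A is the pullback of an algebraic representation of $SL(g-1;\C)$ in case $(1)$, and of $Sp(2g;\C)$ in case $(2)$.
\end{cora}

As for finite quotients, the proper subgroups of least index were found by Berrick, Gebhardt and Paris \cite{bgp} for $\Mod(\Sigma_g)$ and by Szepietowski \cite{sz2} for $\T_g$. Kielak and Pierro \cite{kp} proved that the smallest nontrivial quotient of $\Mod(\Sigma_g)$, $g\geq3$, is $Sp(2g;\Z_2)$, whose order is about $2^{2g^2+g}$. Theorem~A controls quotients of doubly exponential order (see Theorem~\ref{tfin}).

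\begin{thmb}
Let $g$ be sufficiently large. The Torelli group has nilpotent image in
\begin{enumerate}
\item every quotient of $\T_g$ of order at most $2^{2^{g/11}}$, and
\item every quotient of $\Mod(\Sigma_g)$ of order at most $2^{2^{g/3}}$.
\end{enumerate}
\end{thmb}

\begin{corb}
Let $Q$ be a quotient as in Theorem~B. If $Q$ is simple, then
\begin{enumerate}
\item $Q$ is $Sp(2\lfloor\frac{g-1}{2}\rfloor;\Z_2)$, or $PSL(g-1;\Z_p)$ for an odd prime $p$, in case $(1)$;
\item $Q$ is $PSp(2g;\Z_p)$ for a prime $p$, in case $(2)$.
\end{enumerate}
Whether or not $Q$ is simple, it is generated by every set of mapping classes that generates modulo the commutator subgroup of the Torelli group.
\end{corb}

In the orientable case both theorems are sharp up to the constants in the exponents. Indeed, for large $g$, Dunfield and Thurston \cite{dt} showed that $\Mod(\Sigma_g)$ acts as a full alternating group on each orbit of epimorphisms $\pi_1(\Sigma_g)\to A_5$, taken up to automorphisms of $A_5$. These orbits have fewer than $60^{2g}$ points, and the Torelli group maps onto the alternating groups. We have not tried to optimize our constants.

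The proof of Theorem~A is an induction on the largest number of operators $t_c-1$, for disjoint curves $c$, that have nonzero product. We call this number the degree. It is modelled on the degree of a polynomial functor \cite{em} and of a coefficient system \cite{rw}, but it is defined on a single surface. Restricting to commuting subsurface groups goes back to \cite{fh,ko}, and the search for a homologically invisible handle in Lemma~\ref{lglob} follows an idea of Putman \cite{pu2}.

\section{Background on twist subgroups and Torelli groups}\label{S2}

Surfaces are compact and connected. Mapping classes fix the boundary pointwise and preserve the orientation if there is one, and they are composed as functions. A \emph{curve} is a two-sided simple closed curve, and $t_c$ is a Dehn twist about $c$. Inside an orientable subsurface all twists are taken in the same direction. We write $\T(S)$ for the subgroup of $\Mod(S)$ generated by Dehn twists. It is all of $\Mod(S)$ if $S$ is orientable. If $S$ is nonorientable of genus at least $2$, it has index two and the crosscap slides lie in the other coset \cite{ko2,st}. For a subsurface $F\subset S$, the image of $\T(F)$ in $\T(S)$ is again denoted by $\T(F)$.

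A \emph{handle} is a one-holed torus, and $h(S)$ is the largest number of disjoint handles in $S$. Thus $h(S)=g$ in orientable genus $g$, and $h(S)=\lfloor\frac{g-1}{2}\rfloor$ in nonorientable genus $g$. A \emph{system} is a family $d$ of disjoint curves such that the cut surface $S\sm d$ is connected, and is nonorientable if $S$ is. A curve which is a system by itself is called \emph{regular}. We use three standard properties.

\begin{itemize}
\item[(P1)] \textbf{Change of coordinates.} A system of $j$ curves lies in $j$ disjoint handles, and cutting along it lowers $h(S)$ by $j$. For $j<h(S)$, the group $\T(S)$ is transitive on systems of $j$ curves.

\item[(P2)] \textbf{Regular twists.} If $h(S)\geq3$, then $\T(S)$ is perfect and is generated by twists about regular curves. (Every curve lies in an orientable subsurface of genus at least $2$, and every regular curve lies in one of genus $3$.) If two curves meet once, then a quotient of $\T(S)$ in which their twists agree is trivial.

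\item[(P3)] \textbf{Pushing a hole.} Let $P$ be obtained from $S$ by removing a disc, with new boundary component $p$. There is a Birman exact sequence
\[
1\to U\to\T(P)\to\T(S)\to1 .
\]
Here $U$ is the fundamental group of the unit tangent bundle of $\tilde S$, where $\tilde S$ is $S$ if $S$ is orientable and the orientation double cover otherwise. The group $U$ is generated by $t_p$ and the pushes of $p$ along two-sided simple loops. Up to a power of $t_p$, such a push is $t_\gamma t_{\gamma'}^{-1}$, where $\gamma,\gamma',p$ bound a pair of pants. If $S$ has boundary, we may regard $S$ as a subsurface of $P$, and then $\T(P)=U\rtimes\T(S)$.
\end{itemize}

\begin{lemma}\label{lgen}
Let $S$ be a regular neighbourhood of $S_0\cup c$, where $h(S_0)\geq3$ and $c$ is a curve meeting $S_0$ in a single arc. Assume that cutting $S_0$ along this arc gives a connected surface, which is nonorientable if $S$ is. Then $\T(S)$ is generated by $\T(S_0)$ and $t_c$.
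\end{lemma}

\begin{proof}
For orientable $S$ this is well known, and genus two is enough for $S_0$ (compare \cite[Section 4.4]{fm}). Let $S$ be nonorientable, let $W=\langle\T(S_0),t_c\rangle$, and let $\alpha$ be the cocore of the band added to $S_0$. The curves that satisfy the hypothesis on $c$ form one $\T(S_0)$-orbit, so their twists lie in $W$. If $\gamma$ is any curve meeting $\alpha$ once, join it by arcs to two handles in the complement of $\alpha\cup\gamma$. A neighbourhood of the result is orientable, and the orientable case gives $t_\gamma\in W$. Hence it suffices to generate $\T(S)$ by twists about curves that meet $\alpha$ at most once.

If $\alpha$ joins two boundary components, this follows from (P3) applied to one of them. Otherwise, cap the boundary components not met by $\alpha$. By Omori \cite{om}, the twist subgroup of the capped surface is generated by the twists about a chain of curves and about two more curves near the start of the chain. Up to a homeomorphism, $\alpha$ meets just one of these curves, and meets it once: the last curve of the chain if $\alpha$ is one-sided, and the last but one if $\alpha$ is two-sided. Now restore the boundary components one at a time by (P3). The loops that generate $U$ can be chosen to meet $\alpha$ at most once.
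\end{proof}

If $S$ has at most one boundary component, its Torelli group $\I(S)$ is the kernel of the action on $H_1(S;\Z)$. It lies in $\T(S)$, because a crosscap slide acts on rational homology with determinant $-1$.

Let $S$ have one boundary component. A \emph{plug} is an orientable subsurface $Z$ with one boundary component that meets $\partial S$ in an interval. It is oriented by means of a fixed orientation of $\partial S$. The closure $S\sm Z$ of its complement has one boundary component, and
\[
H_1(S;\Z)=H_1(Z;\Z)\oplus H_1(S\sm Z;\Z).
\]
We write $\pi_Z$ for the projection onto the first summand. Our models are the boundary connected sums
\[
S_j=R\,\natural\,H_1\,\natural\cdots\natural\,H_j ,
\]
where the $H_i$ are handles and $R$ is a disc, a M\"obius band or a one-holed Klein bottle. Every surface with one boundary component is some $S_j$, and $h(S_j)=j$. Sums of consecutive handles are regarded as plugs, attached to the boundary in their natural order.

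\begin{theorem}\label{tknown}
Let $S$ have one boundary component.
\begin{enumerate}
\item \cite{pu,cp} If $S=S_h$ is orientable and $h\geq3$, then $\I(S)$ is generated by the groups $\I(S_{ijl})$, where $S_{ijl}$ is the plug formed by $H_i,H_j,H_l$ and a collar of the boundary interval along which the handles are attached.
\item \cite{hk,kob} If $S$ is nonorientable of genus at least $5$, then $\I(S)$ is normally generated in $\Mod(S)$ by the twist about the boundary of a one-holed Klein bottle and a bounding pair map of genus one. The same holds for $N_g$, $g\geq5$.
\item \cite{mp,gp} If $S$ is nonorientable, then every automorphism of $H_1(S;\Z)$ that fixes $[\partial S]$ and preserves the intersection pairing modulo $2$ is induced by an element of $\Mod(S)$.
\end{enumerate}
\end{theorem}

A group acts \emph{unipotently} on a vector space if a power of its augmentation ideal acts as zero. A normal subgroup acts unipotently on a finite-dimensional module if and only if it acts trivially on all composition factors.

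\begin{lemma}\label{lU}
Let $S$ have one boundary component and let $U$ be as in \textup{(P3)}. Then $\I(S)$ acts unipotently on $H_1(U;K)$, for every field $K$.
\end{lemma}

\begin{proof}
The space $H_1(U;K)$ is an extension of $H_1(\tilde S;K)$ by the line spanned by $t_p$, which is fixed. So it is enough to see that $\I(S)$ acts trivially on the torsion-free group $H_1(\tilde S;\Z)$. This is clear if $S$ is orientable. Otherwise, by Poincar\'e duality, $H_1(\tilde S;\Q)$ is the sum of $H_1(S;\Q)$ and $H^1(S,\partial S;\Q)$, and $\I(S)$ acts trivially on both.
\end{proof}

\section{Representations of small dimension}\label{S3}

Fix a field $K$. All modules are finite-dimensional over $K$. For a curve $c$ put $x_c=t_c-1$, and for a system $d=(d_1,\dots,d_j)$ put $x_d=x_{d_1}\cdots x_{d_j}$. Reversing a twist multiplies $x_c$ by a unit that commutes with it, so kernels and images do not depend on the directions chosen.

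The \emph{degree} of a nonzero $\T(S)$-module $V$ is the largest size of a system $d$ with $x_dV\neq0$. The degree does not increase on passing to a subquotient or to a subsurface. If $d$ realizes the degree of $V$, then $x_dV$ is killed by $x_c$ for every regular curve $c$ of $S\sm d$. By (P2), it follows that
\begin{equation}\label{etop}
x_dV \text{ is fixed by } \T(S\sm d),\quad\text{provided that } h(S\sm d)\geq3 .
\end{equation}

We first show that a module of small dimension has small degree.

\begin{lemma}\label{ldim}
Let $h=h(S)$ and $n\leq h-2$. If a $\T(S)$-module $V$ has degree at least $n$, then $(\dim V)^2\geq2^n\binom{h}{n}$.
\end{lemma}

\begin{proof}
Take disjoint handles $H_1,\dots,H_h$, and curves $a_i,b_i\subset H_i$ that meet once. Let $p_i,q_i$ be the operators by which $t_{a_i},t_{b_i}$ act on $V$, and let $y_i=p_iq_i-q_ip_i$. We claim that $\prod_{i\in A}y_i\neq0$ for every set $A$ of $n$ indices.

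Let $i\in A$, let $z$ be a product of one factor $y_l$ or $x_{a_l}$ for each $l\in A\sm\{i\}$, and suppose that $y_iz=0$. The handle $H_i$ and two handles with indices outside $A$ lie in an orientable subsurface of genus $3$ that misses the other handles indexed by $A$. Its mapping class group acts on $zV$. On this space $p_i$ and $q_i$ commute, so they agree by the braid relation, and the action is trivial by (P2). Thus $x_{a_i}z=0$. If $\prod_{i\in A}y_i$ were zero, we could replace its factors one at a time and obtain $\prod_{i\in A}x_{a_i}=0$. By (P1) this contradicts the assumption on the degree, and the claim follows.

Now consider the $2^n\binom hn$ operators $\prod_{i\in A}r_i$, where $|A|=n$ and $r_i\in\{p_i,q_i\}$. Choose one of them. For each $i\in A$, take the commutator with the member of $\{p_i,q_i\}$ that is not $r_i$. This sequence of commutators sends the chosen operator to $\pm\prod_{i\in A}y_i$ and all the others to zero. Hence the operators are linearly independent in $\mathrm{End}(V)$.
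\end{proof}

From now on we use only the degree. The next result is the main local step.

\begin{proposition}\label{ppush}
Let $S$ have one boundary component, let $h(S)\geq k+3$, and let $P$ and $U$ be as in \textup{(P3)}. Then $U$ acts unipotently on every $\T(P)$-module of degree at most $k$.
\end{proposition}

\begin{proof}
Since $U$ is normal, it suffices to find a nonzero $U$-fixed vector in every nonzero module $V$ of degree at most $k$. Choose a system that realizes the degree of $V$, and disjoint handles $H_i$, $i\in J_0$, each containing one of its curves. For $J\subset J_0$, call a subspace $E\subset V$ a \emph{$J$-space} if
\begin{itemize}
\item $E$ is invariant under $\Mod(H_i)$ for all $i\in J$, and
\item for every choice $e=(e_i)_{i\in J}$ of nonseparating curves $e_i\subset H_i$, the space $x_eE$ is nonzero and is fixed by $\T(P\sm e)$.
\end{itemize}
By the first condition, $x_eE$ is nonzero for all choices of $e$ as soon as it is nonzero for one. By \eqref{etop}, $V$ is a $J_0$-space. Take $J$ minimal such that a $J$-space $E$ exists. Choose curves $b_i,c_i\subset H_i$ that meet once, put $d=(c_i)_{i\in J}$, and let $w$ be a nonzero vector of $x_dE$. We shall prove that $U$ fixes $w$.

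Fix $i\in J$ and write $b=b_i$, $c=c_i$. Let $\tau$ be an arc from $p$ to $\partial H_i$ whose interior misses all the handles. A neighbourhood $Y$ of $p\cup\tau\cup H_i$ is a two-holed torus. Let $\varphi$ be the push of $p$ inside $Y$ along a loop parallel to $c$. It is supported off $c$, and the curve $b'=\varphi(b)$ bounds a pair of pants together with $b$ and $p$. The curve $c$ meets each of $b$ and $b'$ once.

Let $e$ be any choice of nonseparating curves in the handles $H_l$, $l\in J\sm\{i\}$. Put $W=x_eE$, a space invariant under $\Mod(H_i)$. Let $z\in x_cW$ and
\[
u=x_bz-x_{b'}z .
\]
Since $E$ is a $J$-space, $\varphi$ fixes $x_cW$ pointwise, and $x_bz\in x_bW$ is fixed by $\T(P\sm(e\cup b))$. Therefore
\[
x_{b'}z=\varphi x_b\varphi^{-1}z=\varphi x_bz ,
\]
and this vector is fixed by $\T(P\sm(e\cup b'))$. So $u$ is fixed by $\T(P_0)$, where $P_0$ is $P\sm e$ with the pair of pants removed. Moreover $\varphi$ commutes with $x_c$, and $x_cx_bz\in x_cW$. Hence
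\[
x_cu=(1-\varphi)\,x_cx_bz=0 .
\]
The surface $P\sm e$ is a regular neighbourhood of $P_0\cup c$, and $h(P_0)\geq3$. By Lemma~\ref{lgen}, $u$ is fixed by $\T(P\sm e)$.

Now let $E'=(x_b-x_{b'})x_cE$. This space is invariant under $\Mod(H_l)$ for all $l\in J\sm\{i\}$, and we have just shown that $x_eE'$ is fixed by $\T(P\sm e)$ for every $e$. By the minimality of $J$, it is not a $(J\sm\{i\})$-space. Thus $x_eE'=0$ for every $e$, and in particular $t_bw=t_{b'}w$. So $w$ is fixed by the push of $p$ along a loop that follows $\tau$, crosses $c_i$ once and returns along $\tau$.

The vector $w$ is also fixed by $t_p$ and by the pushes along two-sided loops that miss $d$, since these lie in $\T(P\sm d)$. Together these elements generate $U$. In the orientable case one arc $\tau$ for each $i$ is enough. In the nonorientable case we use two arcs for each $i$, which differ by a one-sided loop.
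\end{proof}

In the next two lemmas $S=S_h$ and $S'=S_{h-1}$. The first one provides the inductive step on $S'$.

\begin{lemma}\label{lsub}
Let $h\geq k+4$, let $V$ be an irreducible $\T(S)$-module of degree at most $k$, and let $a$ be a nonseparating curve in $H_h$. If $\I(S')$ acts unipotently on $x_aV$, then it acts unipotently on $V$.
\end{lemma}

\begin{proof}
If $x_aV=0$, then $V$ is trivial by (P1) and (P2). So assume that $x_aV\neq0$. Let $V'$ be the space of vectors killed by some power of the augmentation ideal of $\I(S')$. It contains $x_aV$. It is invariant under $\T(S')$, which normalizes $\I(S')$, and under $\Mod(H_h)$, which centralizes it.

Join $a$ to $S'$ by an arc, and let $P$ be a neighbourhood of the union. Then $P$ is $S'$ with one more hole, bounded by a copy of $a$, and $\T(P)=U\rtimes\T(S')$. Let $\mathcal A$ be the image of $K[U]$ in $\mathrm{End}(V)$, and let $\mathfrak u$ be the image of its augmentation ideal. By Proposition~\ref{ppush}, $\mathfrak u$ is nilpotent. Under conjugation by $\T(S')$, each $\mathfrak u^j/\mathfrak u^{j+1}$ is a quotient of $H_1(U;K)^{\otimes j}$. By Lemma~\ref{lU}, $\I(S')$ acts unipotently on $\mathcal A$, and hence on $\mathcal A\otimes V'$. The evaluation map $\mathcal A\otimes V'\to V$ is equivariant, so its image lies in $V'$. Thus $V'$ is invariant under $U$.

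By Lemma~\ref{lgen}, $\T(S)$ is generated by $\T(P)$ and the twist about a curve of $H_h$ that meets $a$ once. Hence $V'$ is a nonzero submodule, and $V'=V$.
\end{proof}

To pass from $S'$ to $S$, we look for a vector that is fixed by a Torelli group and is also fixed by everything outside a small plug. Put $A=H_1\natural\cdots\natural H_k$.

\begin{lemma}\label{lvec}
Let $m\geq\max(k,3)$ and $h\geq m+k+1$. Let $V$ be a nonzero $\T(S)$-module of degree at most $k$ on which $\I(S')$ acts unipotently. Then some nonzero $w\in V$ is fixed by both $\I(S_m)$ and $\T(S\sm A)$.
\end{lemma}

\begin{proof}
Let $\mathfrak i$ be the augmentation ideal of $\I(S')$. For $v\in V$, let $\ell(v)$ be the least $n$ with $\mathfrak i^nv=0$. Since $\I(S')$ is normal in $\T(S')$, we have $\ell(rv)\leq\ell(v)$ for all $r\in K[\T(S')]$.

Call a nonzero vector \emph{small} if it is fixed by $\T(S\sm d)$ for some system $d\subset S'$ of at most $k$ curves. Small vectors exist by \eqref{etop} and (P1). Choose a small vector $w$ with $\ell(w)$ minimal. After applying an element of $\T(S')$, we may assume that its system lies in $A$. Then $w$ is fixed by $\T(S\sm A)$.

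Suppose that $u=(f-1)w\neq0$ for some $f\in\I(S_m)$. Then $\ell(u)<\ell(w)$, and $u$ is fixed by $\Mod(H_{m+1}\natural\cdots\natural H_h)$. Let $j\geq0$ be the largest number for which there is a system $d'$ of $j$ curves in $S_{m+j}$ with $x_{d'}u\neq0$. We have $j\leq k$, so $m+j<h$. Put $w'=x_{d'}u$.

The vector $w'$ is fixed by $\Mod(H_{m+j+1}\natural\cdots\natural H_h)$, because this group is supported off $d'$ and fixes $u$. By the maximality of $j$, it is killed by $x_c$ for every regular curve $c$ of $S_{m+j+1}\sm d'$. So it is also fixed by $\T(S_{m+j+1}\sm d')$. These two groups generate $\T(S\sm d')$. Indeed, by two applications of Lemma~\ref{lgen}, each further handle $H_{l+1}$ is added by means of two curves in $H_l\natural H_{l+1}$. Hence $w'$ is small. But $d'\subset S'$, so $\ell(w')\leq\ell(u)<\ell(w)$, a contradiction.
\end{proof}

In the orientable case, Theorem~\ref{tknown}(1) will show that this vector is fixed by the whole Torelli group. In the nonorientable case we have only normal generators, and two more lemmas are needed. Homology is taken with integer coefficients.

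\begin{lemma}\label{lmove}
Let $F$ be nonorientable with one boundary component. Let $Z$ and $B$ be plugs of genus $k$ and $4k+1$, attached along disjoint intervals but otherwise allowed to intersect. Then there are a plug $H\subset B$ of genus one and an element $f\in\I(F)$ such that $f(H)$ is disjoint from $Z$.
\end{lemma}

\begin{proof}
We first choose $H$ with $\pi_Z\pi_H=\pi_H\pi_Z=0$. The first equation asks that $2k$ linear forms on $H_1(B)$ vanish on $H_1(H)$. The second asks that $H_1(H)$ be orthogonal, for the symplectic form of $B$, to the projections to $H_1(B)$ of a basis of $H_1(Z)$. The form is unimodular, so both hold if $H_1(H)$ is orthogonal to $4k$ given vectors of $H_1(B)$. The group $Sp(8k+2;\Z)$ can move any $4k$ vectors into the span of the first $4k$ handles, one vector at a time. Since $\Mod(B)$ maps onto this group, $H$ exists.

Let $H_0$ be a plug of genus one that is disjoint from $Z$ and is attached along the same interval as $H$. We have two splittings
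\[
H_1(F)=H_1(Z)\oplus H_1(H)\oplus L=H_1(Z)\oplus H_1(H_0)\oplus L_0 ,
\]
where $L=\ker\pi_Z\cap\ker\pi_H$ and $L_0=\ker\pi_Z\cap\ker\pi_{H_0}$. Both are orthogonal modulo $2$. Write $[\partial F]=2\kappa$. The class $\kappa$ is primitive, lies in both $L$ and $L_0$, and satisfies $x\cdot x=x\cdot\kappa$ modulo $2$ for all $x$. Thus the pairings on $L/2L$ and $L_0/2L_0$ are nondegenerate and not alternating. They are therefore isometric, and an isometry must fix the reduction of $\kappa$. Using bases that begin with $\kappa$, we lift such an isometry to an isomorphism $L\to L_0$ that fixes $\kappa$. Together with the identity of $H_1(Z)$ and a symplectic isomorphism $H_1(H)\to H_1(H_0)$, it defines an automorphism $\theta$ of $H_1(F)$.

By Theorem~\ref{tknown}(3), $\theta$ is induced by a diffeomorphism $\phi$ supported in $F\sm Z$. Choose a diffeomorphism $\psi$ of $F$, fixing the boundary, with $\psi(H)=H_0$. Then $\theta\psi_*^{-1}$ preserves the splitting defined by $H_0$ and has determinant one on $H_1(H_0)$. By Theorem~\ref{tknown}(3) again, it is induced by a diffeomorphism $\chi$ that preserves $H_0$. The element $f=\phi^{-1}\chi\psi$ lies in $\I(F)$, and $f(H)=\phi^{-1}(H_0)$ is disjoint from $Z$.
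\end{proof}

\begin{lemma}\label{lglob}
Let $F=S_{n+1}$ be nonorientable, where $n\geq9k+6$. A subgroup $\Gamma$ of $\T(F)$ that contains $\I(S_n)$ and $\T(F\sm A)$ contains $\I(F)$.
\end{lemma}

\begin{proof}
The group $\T(F\sm A)$ is transitive on the plugs of genus one that are disjoint from $A$, up to isotopies in which the attaching interval may slide. One of these plugs is $H_{n+1}$. Hence $\Gamma$ contains $\I(F\sm H)$ for every such plug $H$.

Let $X=\T(F)/\Gamma$. Call a plug $H$ of genus one \emph{free} for $\xi\in X$ if $\xi=\gamma\Gamma$ for some diffeomorphism $\gamma$ with $\gamma(A)\cap H=\emptyset$. By the previous paragraph,
\begin{equation}\label{efree}
\I(F\sm H)\text{ fixes }\xi\text{ whenever }H\text{ is free for }\xi .
\end{equation}
Consider the plugs
\[
B_1=H_{k+5}\natural\cdots\natural H_{5k+5},\qquad B_2=H_{5k+7}\natural\cdots\natural H_{9k+7},
\]
both of genus $4k+1$.

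We claim that $\xi$ has a free plug in $B_1$ if and only if it has one in $B_2$. Let $H\subset B_1$ be free for $\xi=\gamma\Gamma$. Apply Lemma~\ref{lmove} to the plugs $\gamma(A)$ and $B_2$ of $F\sm H$. It gives a plug $H'\subset B_2$ and $f\in\I(F\sm H)$ such that $f^{-1}\gamma(A)$ is disjoint from $H'$. By \eqref{efree}, $\xi=f^{-1}\gamma\Gamma$, so $H'$ is free for $\xi$. The converse is proved in the same way.

By Lemma~\ref{lgen}, $\T(F)$ is generated by $\T(S_3)$ and the groups $\Mod(H_l\natural H_{l+1})$, $l\geq3$. Each of these subgroups is supported off $B_1$ or off $B_2$. If $s$ is supported off $B_i$ and $H\subset B_i$ is free for $\xi$, then $H$ is free for $s\xi$. Hence the set of points that have a free plug in $B_1$ is invariant under $\T(F)$. It contains the coset $\Gamma$, so it is all of $X$.

By \eqref{efree}, $\I(F\sm B_1)$ acts trivially on $X$. So $\Gamma$ contains the normal closure of $\I(F\sm B_1)$ in $\T(F)$. This is also its normal closure in $\Mod(F)$, since a crosscap slide in $F\sm B_1$ normalizes $\I(F\sm B_1)$. By Theorem~\ref{tknown}(2), the normal closure is $\I(F)$.
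\end{proof}

The main theorem of this section follows.

\begin{theorem}\label{tdeg}
Let $S$ have one boundary component. Assume that
\begin{enumerate}
\item $S$ is nonorientable and $h(S)\geq10k+7$, or
\item $S$ is orientable and $h(S)\geq2k+4$.
\end{enumerate}
Then $\I(S)$ and the twists about regular curves act unipotently on every $\T(S)$-module of degree at most $k$.
\end{theorem}

\begin{proof}
Write $S=S_h$ and $S'=S_{h-1}$. A regular twist is conjugate, up to inversion, to the element $t_p$ of the group $U$ in the proof of Lemma~\ref{lsub}. So it acts unipotently by Proposition~\ref{ppush}.

For $\I(S)$ we use induction on $k$. If $k=0$, the module is trivial by (P2). Let $k\geq1$. Passing to composition factors, we may assume that the module $V$ is irreducible. If $a\subset H_h$ is nonseparating, then $x_aV$ is zero or is a $\T(S')$-module of degree at most $k-1$. The induction hypothesis applies to $S'$, so $\I(S')$ acts unipotently on $x_aV$. By Lemma~\ref{lsub}, it acts unipotently on $V$.

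Let $m=9k+6$ in case (1) and $m=k+3$ in case (2). Then $h\geq m+k+1$. Lemma~\ref{lvec} gives a nonzero vector $w$ whose stabilizer $\Gamma$ contains $\I(S_m)$ and $\T(S\sm A)$.

In case (1), apply Lemma~\ref{lglob} to $\Gamma\cap\T(S_{n+1})$ for $n=m,\dots,h-1$ in turn. We obtain $\I(S)\subset\Gamma$. In case (2), each plug $S_{ijl}$ is carried into $S_{k+3}$ by a mapping class supported in $H_{k+1}\natural\cdots\natural H_h$. This mapping class lies in $\Gamma$, so $\I(S_{ijl})\subset\Gamma$. Theorem~\ref{tknown}(1) gives $\I(S)\subset\Gamma$ again.

Thus the normal subgroup $\I(S)$ has a nonzero fixed vector in the irreducible module $V$, and so it acts trivially.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $S$ be the closed surface with an open disc removed, and let $h=h(S)$. Capping maps $\T(S)$ onto the given group and $\I(S)$ onto its Torelli group. (In the nonorientable case the second statement follows from Theorem~\ref{tknown}(2).) So we may regard $V$ as a $\T(S)$-module.

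In case (1) we have $h\geq(g-2)/2$ and $h\geq12$. Put $k=\lfloor(h-7)/10\rfloor$. Then $h\geq8(k+1)$ and $k+1\geq(h-6)/10$. If $V$ had degree at least $k+1$, Lemma~\ref{ldim} would give
\[
\dim V\geq\Big(\frac{2h}{k+1}\Big)^{(k+1)/2}\geq4^{k+1}\geq2^{(g-14)/10},
\]
contrary to the hypothesis.

In case (2) we have $h=g$. Put $k=\lfloor g/2\rfloor-2$. Then $h\geq2(k+1)$, and degree at least $k+1$ would give $\dim V\geq2^{k+1}>2^{g/2-2}$ in the same way.

In both cases $V$ has degree at most $k$, and Theorem~\ref{tdeg} applies.
\end{proof}

\begin{proof}[Proof of Corollary A]
Let $G$ be the given group, let $\I$ be its Torelli group, and let $\rho$ be the representation. By Theorem~A, $\rho$ factors through $G/\I$. This group is $Sp(2g;\Z)$ in case (2). In case (1) it maps with finite kernel onto a subgroup of finite index of $SL(g-1;\Z)$ \cite{mp}. By the superrigidity theorem of Bass, Milnor and Serre \cite[Section 16]{bms}, $\rho$ agrees on a normal subgroup of finite index with the pullback $\rho_0$ of an algebraic representation on the same space.

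By Zariski density, $\rho_0(f)^{-1}\rho(f)$ commutes with the image of $\rho_0$ for every $f\in G$. So $f\mapsto\rho_0(f)^{-1}\rho(f)$ is a representation with finite image. For a regular twist $f$, the commuting operators $\rho_0(f)$ and $\rho(f)$ are both unipotent, the second by Theorem~\ref{tdeg}. Their quotient is unipotent and has finite order, so it is trivial. Regular twists generate $G$, and therefore $\rho=\rho_0$.
\end{proof}

\section{Finite quotients of small order}\label{S4}

In this section $G$ is $\T_g$ or $\Mod(\Sigma_g)$, and $\I$ is its Torelli group. We put $D=2^{g/10-2}$ in the first case and $D=2^{g/2-2}$ in the second. For large $g$, the group $G$ has no proper subgroup of index less than $D$, since the least such index is $2^{h-1}(2^h-1)$, where $h=\lfloor\frac{g-1}{2}\rfloor$ or $h=g$, respectively \cite{sz2,bgp}.

We use two consequences of the classification of finite simple groups. First, the outer automorphism group of a finite simple group is solvable. Second, there is a constant $C\geq1$ such that every nonabelian finite simple group $L$ has a faithful representation, over some field, of dimension at most $C\log_2|L|$. One takes the permutation representation for alternating groups and the adjoint representation for groups of Lie type, and the sporadic groups are absorbed into $C$.

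\begin{theorem}\label{tfin}
Let $g$ be sufficiently large, and let $Q$ be a finite quotient of $G$ with $C\log_2|Q|<D$. Then the image of $\I$ in $Q$ is nilpotent.
\end{theorem}

\begin{proof}
It is enough to show that $\I$ acts trivially on every chief factor $M$ of $Q$. The chief series then cuts out a central series in the image of $\I$.

If $M$ is abelian, it is an irreducible $G$-module over some $\Z_p$, of dimension at most $\log_2|Q|$. By Theorem~A, $\I$ acts trivially on it.

Otherwise $M=L^r$, where $L$ is nonabelian and simple and $r\leq\log_2|Q|<D$. The group $G$ permutes the $r$ factors transitively, so $r=1$. The image of $G$ in $\mathrm{Aut}(L)$ contains $L$. Since $G$ is perfect and $\mathrm{Out}(L)$ is solvable, this image equals $L$. A faithful representation of $L$ of dimension at most $C\log_2|L|$ is then a representation of $G$ to which Theorem~A applies. So the image of $\I$ in $L$ is a nilpotent normal subgroup, and it is trivial.
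\end{proof}

For large $g$ we have $C\,2^{g/11}<2^{g/10-2}$ and $C\,2^{g/3}<2^{g/2-2}$. Thus Theorem~B follows from Theorem~\ref{tfin}.

\begin{proof}[Proof of Corollary B]
Let $N$ be the image of $\I$ in $Q$. It is nilpotent and normal, so $[N,N]$ lies in the Frattini subgroup of $Q$. This proves the statement on generators.

Suppose that $Q$ is simple. It is nonabelian because $G$ is perfect. Hence $N$ is trivial, and $Q$ is a quotient of $G/\I$. In case (2) this group is $Sp(2g;\Z)$. By the congruence subgroup property \cite{bms}, its finite simple quotients are the groups $PSp(2g;\Z_p)$.

In case (1), the group $G/\I$ maps to $SL(g-1;\Z)$, the kernel is a finite $2$-group, and the image $\Lambda$ contains the principal congruence subgroup of level $2$ \cite{mp}. So $Q$ is a quotient of $\Lambda$. By the congruence subgroup property, $Q$ is a quotient of $SL(g-1;\Z_n)$ for some odd $n$, or of the reduction of $\Lambda$ modulo a power of $2$. The first possibility gives $PSL(g-1;\Z_p)$ with $p$ odd. In the second, $Q$ is a quotient of the reduction of $\Lambda$ modulo $2$, since the kernel of the further reduction is a $2$-group. It is then a quotient of the isometry group of $H_1(N_g;\Z_2)$. That group is an extension of $Sp(2\lfloor\frac{g-1}{2}\rfloor;\Z_2)$ by a $2$-group (see \cite{apy}), which gives the remaining case.
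\end{proof}

\end{document}
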